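\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\ot}{\otimes}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Kaplansky's fifth conjecture in odd dimension]
{On Kaplansky's Fifth Conjecture for Hopf Algebras of Odd Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Kaplansky's fifth conjecture from 1975 \cite{K} asserts that the antipode $S$ of a finite-dimensional Hopf algebra $A$ is an involution as soon as $A$ or $A^*$ is semisimple. In characteristic zero this is a theorem of Larson and Radford \cite{LR1,LR2}. In characteristic $p$, Etingof and Gelaki \cite{EG1} proved it when $A$ and $A^*$ are both semisimple, by lifting $A$ to characteristic zero. When only $A$ is semisimple no lifting theorem is available. As far as we know, the conjecture has then been established only for $p$ very large compared with $d=\dim A$ (\cite{So}, improved to $p>d^{\varphi(d)/2}$ in \cite{EG1}), and for special classes such as connected \cite{Ma} and minimal quasitriangular \cite{EG1} Hopf algebras.

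In this paper we prove, in Theorem \ref{main}, that the conjecture holds for every Hopf algebra of odd dimension over every field of characteristic different from $2$. No relation between $p$ and $d$ is assumed. In particular $p$ may divide $d$, in which case $A$ and $A^*$ are never both semisimple. Instead of lifting the Hopf algebra we lift eigenvalues, and work with Brauer traces. The proof has two ingredients. The first is Theorem \ref{real}, which says that the pivotal element of $A$ has real Brauer trace on every module. It comes from the $p$th power map of the algebra $A^*$. The second is Theorem \ref{burnside}, which says that in odd dimension $A$ has no nontrivial self-dual simple module. This was proved by Kashina, Sommerh\"auser and Zhu \cite{KSZ1} for cosemisimple $A$. We derive it from the Periodicity Theorem \ref{period} for Brauer lifts of Frobenius--Schur indicators, which also yields a version of Cauchy's theorem (Theorem \ref{cauchy}). The two ingredients are then combined as in Burnside's argument that a group of odd order has no nontrivial real element.

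As applications, we show in Corollary \ref{coss} that a semisimple Hopf algebra of odd dimension in characteristic $p>2$ is cosemisimple exactly when $p\nmid d$, and in Theorem \ref{dickson} that in any case the $p$-part of $d$ divides the dimension of every projective $A^*$-module. We do not settle the conjecture in even dimension, or in characteristic $2$. The paper ends with Theorem \ref{selfconj}, which gives $S^4=I$ in any dimension under a congruence condition on $p$.

\section{Brauer traces}

All Hopf algebras and modules in this paper are finite-dimensional, and $I$ denotes the identity map. Unless we say otherwise, the ground field is $k=\overline{\F}_p$. Let $\cO$ be the ring of Witt vectors of $k$ and $F$ its Frobenius automorphism. For $\mu\in k$ let $\hat\mu\in\cO$ be the Teichm\"uller lift, which is $0$ or a root of unity. We fix an embedding into $\overline{\Q}$ of the subring of $\cO$ generated by these lifts.

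The \emph{Brauer trace} of an operator $T$ on a finite-dimensional $k$-vector space is $\Br(T)=\sum\hat\mu$, summed over the eigenvalues of $T$ with their algebraic multiplicities. It is an algebraic integer which reduces to $\tr(T)$ modulo $p$, and $\Br(T\ot T')=\Br(T)\Br(T')$.

The first lemma is a form of a classical congruence for traces of powers (see \cite{Z}).

\begin{lemma}\label{witt}
Let $T$ be a square matrix over $k$, and $\tilde T$ any lift of $T$ to $\cO$. Then $\tr(\tilde T^{p^s})\equiv F^s(\Br T)\pmod{p^{s+1}}$ for all $s\ge0$.
\end{lemma}

\begin{proof}
Expand $\tr((X+pY)^{p^s})$ as a sum over words in $X$ and $Y$, and group the words into orbits under cyclic rotation. If a word containing $Y$ has an orbit of size $p^j$, then it contains at least $p^{s-j}$ letters $Y$. Its orbit therefore contributes a multiple of $p^{j+p^{s-j}}$, and $j+p^{s-j}\ge s+1$. Thus $\tr(\tilde T^{p^s})$ modulo $p^{s+1}$ does not depend on the lift. Now take a lift conjugate to a triangular matrix with diagonal entries $\hat\mu$.
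\end{proof}

\begin{lemma}\label{orbit}
Let $\ell\ne p$ be a prime, and let $\lambda\in k^\times$ have order divisible by $\ell$. Let $T_1,T_2,\dots$ be operators defined over one finite subfield of $k$, and let $m_r$ be the algebraic multiplicity of $\lambda$ as an eigenvalue of $T_r^{\ell^r}$. Then $m_r\to0$ in $\Z_\ell$.
\end{lemma}

\begin{proof}
Choose a field of definition $\F_q$ containing $\lambda$. The number $m_r$ counts the eigenvalues $\mu$ of $T_r$ with $\mu^{\ell^r}=\lambda$. The map $\mu\mapsto\mu^q$ permutes these eigenvalues and preserves their multiplicities. Each of them has order divisible by $\ell^{r+1}$. Hence the size of each orbit, and so $m_r$, is divisible by the order of $q$ in $(\Z/\ell^{r+1})^\times$. This order tends to infinity and its prime-to-$\ell$ part divides $\ell-1$, so it tends to $0$ in $\Z_\ell$.
\end{proof}

Recall the following facts, due to Brauer \cite{Br}. Let $C$ be a finite-dimensional algebra over an algebraically closed field of characteristic $p$. Then $x\mapsto x^p$ induces an additive map on $C/[C,C]$, and the common kernel of the irreducible characters of $C$ is $[C,C]+\operatorname{Rad}C$.

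\begin{lemma}\label{twisted}
Let $B$ be a finite-dimensional algebra over any algebraically closed field of characteristic $p$, and $\sigma$ an automorphism of $B$ of order $m$ prime to $p$. Suppose that a linear form $\lambda$ on $B$ satisfies $\lambda(xy)=\lambda(y\sigma(x))$ for all $x,y$, and $\lambda(1)\ne0$. Then there are a $B$-module $Y$ and an operator $t$ on $Y$ such that $t^m=I$, $txt^{-1}=\sigma(x)$ on $Y$ for all $x\in B$, and $\tr(t)\ne0$.
\end{lemma}

\begin{proof}
Let $C=\bigoplus_{i\in\Z/m}Bt^i$ be the skew group algebra, with $txt^{-1}=\sigma(x)$. Define a linear form $\phi$ on $C$ by $\phi(xt)=\lambda(x)$ and $\phi(xt^i)=0$ for $i\not\equiv1\pmod m$. Taking $y=1$ in the hypothesis gives $\lambda\circ\sigma=\lambda$. So for $i+j\equiv1\pmod m$ we have
\[
\phi(xt^iyt^j)=\lambda(x\sigma^i(y))=\lambda(\sigma^i(y)\sigma(x))=\lambda(y\sigma^j(x))=\phi(yt^jxt^i).
\]
Hence $\phi$ vanishes on $[C,C]$. Since $\phi(t)\neq0$, we get $t\notin[C,C]$.

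If every irreducible character of $C$ vanished at $t$, then $t$ would be congruent modulo $[C,C]$ to a nilpotent element. Then $t^{p^r}\in[C,C]$ for all large $r$. This is impossible, since $t^{p^r}=t$ whenever $p^r\equiv1\pmod m$. So some simple $C$-module $Y$ has the required properties.
\end{proof}

\section{The Periodicity Theorem}

Let $A$ be a semisimple Hopf algebra of dimension $d$. Let $\Lambda\in A$ be the two-sided integral with $\e(\Lambda)=1$. It acts on a module $V$ as a projector onto the invariants $V^A$. By Radford's formulas \cite{R1,R2}, which hold over any field, there is a grouplike element $g\in A$ such that
\begin{equation}\label{radford}
S^4(x)=gxg^{-1},\qquad \Delta^{op}(\Lambda)=(I\ot\gamma)\Delta(\Lambda),\quad\text{where }\gamma(x)=S^2(x)g.
\end{equation}
This is the distinguished grouplike element, and $g=1$ if and only if $A^*$ is unimodular. By the Nichols--Zoeller theorem \cite{NZ}, $A$ is free over the group algebra generated by any grouplike element, and this group algebra is then semisimple \cite[2.2.2]{Mo}. So the order of a grouplike element divides $d$ and is prime to $p$. We also use the standard fact that $A\ot V$ and $V\ot A$ are free modules of rank $\dim V$.

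Let $W=\sum_ie_i\ot e^i\in A\ot A^*$, where $e_i$ and $e^i$ are dual bases. This element is invertible and satisfies
\begin{equation}\label{W}
(\Delta\ot I)(W)=W_{13}W_{23},\qquad (I\ot\Delta)(W)=W_{12}W_{13}.
\end{equation}
Since $A$ is defined over a finite field, $W$ has finite order. We denote this order by $N$. It is the exponent of $A$ in the sense of Kashina \cite{Ka}.

\begin{lemma}\label{rot}
Let $V,V'$ be $A$-modules, and let $\psi$ be an operator on $V$ with $\psi(S^2(x)v)=x\psi(v)$ for all $x\in A$, $v\in V$. Then $v\ot v'\mapsto v'\ot\psi(v)$ maps $(V\ot V')^A$ into $(V'\ot V)^A$.
\end{lemma}

\begin{proof}
A tensor $z$ in a product of two modules is invariant if and only if $(1\ot x)z=(S(x)\ot1)z$ for all $x\in A$. Let $z\in V\ot V'$ be invariant and let $z'$ be its flip, so that $(S(x)\ot1)z'=(1\ot S^2(x))z'$. Then
\[
(1\ot x)(1\ot\psi)z'=(1\ot\psi)(1\ot S^2(x))z'=(S(x)\ot1)(1\ot\psi)z'.\qedhere
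\]
\end{proof}

In particular, for such $\psi$ the \emph{rotation}
\[
\rho_n(v_1\ot v_2\ot\cdots\ot v_n)=v_2\ot\cdots\ot v_n\ot\psi(v_1)
\]
preserves $(V^{\ot n})^A$, and $\rho_n^n=\psi^{\ot n}$.

A grouplike element $a$ is called \emph{pivotal} if $S^2(x)=axa^{-1}$ for all $x$. For the rest of this section we assume that $A$ has a pivotal element $a$, and we take $\psi=a^{-1}$. Then $\rho_n^n=I$ on $(V^{\ot n})^A$, and we set
\[
\nu_n(V)=\Br\big(\rho_n|(V^{\ot n})^A\big),\qquad n\ge1.
\]
In characteristic zero the trace of the rotation is the $n$th Frobenius--Schur indicator of $V$ \cite{KSZ2,NS}, and it is periodic in $n$. That periodicity is an identity between traces, so it does not carry over directly to Brauer traces. We shall recover it from two congruences, one $p$-adic and one $\ell$-adic.

\begin{proposition}\label{padic}
If $n\equiv n'\pmod{Np^{2s}}$, then $\nu_n(V)\equiv\nu_{n'}(V)\pmod{p^{s+1}}$ in $\cO$ for every $A$-module $V$.
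\end{proposition}

\begin{proof}
Put $P=p^s$. Choose a basis $v_i$ $(i\in J)$ of $V$ with $a^{-1}v_i=\alpha_iv_i$, and define $w_{ij}\in A^*$ by $xv_j=\sum_iw_{ij}(x)v_i$. The integral acts on $V^{\ot n}$ by the matrix $\Pi$ with entries $(w_{i_1j_1}\cdots w_{i_nj_n})(\Lambda)$. Since $\Pi$ is a projector whose image is stable under $\rho_n$, we have $\nu_n(V)=\Br(\Pi\rho_n)$.

Regard $A^*$ as a subalgebra of $\End(A^*)$ by left multiplication. Let $\mathcal E$ be the algebra of $d\times d$ matrices over $\cO$, so that $\mathcal E/p\mathcal E=\End(A^*)$. Choose arbitrary lifts $\tilde w_{ij}\in\mathcal E$ and $\tilde\alpha_i\in\cO$. Choose also a linear form $\tilde\Lambda:\mathcal E\to\cO$ lifting $T\mapsto(T1_{A^*})(\Lambda)$. These choices are independent of $n$. They give a lift $\tilde T_n$ of $\Pi\rho_n$, whose entry in row $(i_1,\dots,i_n)$ and column $(j_1,\dots,j_n)$ is
\[
\tilde\alpha_{j_1}\,\tilde\Lambda(\tilde w_{i_1j_2}\tilde w_{i_2j_3}\cdots\tilde w_{i_nj_1}).
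\]
Therefore
\[
\tr(\tilde T_n^P)=\sum_{i}\ \prod_{u\in\Z/P}\tilde\alpha_{i(1,u)}\,\tilde\Lambda\Big(\prod_{m=1}^n\tilde w_{i(m,u),\,i(m+1,u+1)}\Big),
\]
where the sum is over all maps $i:\Z/n\times\Z/P\to J$, and the inner product is taken in order of increasing $m$.

We now read this sum in the other direction. Let $\tilde\Theta$ be the matrix with rows and columns indexed by $J^{\Z/P}$ and with entries
\[
\tilde\Theta_{\mathbf i\mathbf j}=\bigotimes_{u\in\Z/P}\tilde w_{i_u\,j_{u+1}}\in\mathcal E^{\ot P}.
\]
Then the last formula becomes
\begin{equation}\label{transfer}
\tr(\tilde T_n^P)=\sum_{\mathbf i}\Big(\prod_u\tilde\alpha_{i_u}\Big)\,\tilde\Lambda^{\ot P}\big((\tilde\Theta^n)_{\mathbf i\mathbf i}\big).
\end{equation}
We claim that the reduction $\Theta$ of $\tilde\Theta$ modulo $p$ satisfies $\Theta^{PN}=I$. Granting this, $\tilde\Theta^{P^2N}\equiv I\pmod{p^{s+1}}$. So \eqref{transfer} modulo $p^{s+1}$ depends only on $n$ modulo $NP^2$, and the proposition follows from Lemma \ref{witt}.

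To prove the claim, view $\Theta$ as an operator on $V^{\ot P}\ot(A^*)^{\ot P}$. For $1\le u,v\le P$ let $W_{v,u}$ denote $W$ acting on the $v$th factor $V$ and the $u$th factor $A^*$. Two such operators commute if both of their indices differ. We have $\Theta=W_{1,1}\cdots W_{P,P}\,c$, where $c$ is the cyclic permutation of the factors $V$ with $cW_{v,u}c^{-1}=W_{v-1,u}$ (the index $v$ being read modulo $P$). For $|j|<P$ put $E_j=\prod_{u-v=j}W_{v,u}$. Then
\[
\Theta^P=E_0\,(E_1E_{1-P})\,(E_2E_{2-P})\cdots(E_{P-1}E_{-1}).
\]
Let $0<m<m'<P$. The factors of $E_{m-P}$ have $u\le m$ and $v>P-m$, while those of $E_{m'}$ have $u>m'$ and $v\le P-m'$. So $E_{m-P}$ commutes with $E_{m'}$. Hence $\Theta^P=(E_0\cdots E_{P-1})(E_{1-P}\cdots E_{-1})$, which is conjugate to $E_{1-P}\cdots E_{P-1}$. In this last product the factors with the same $v$ occur in order of increasing $u$, and the factors with the same $u$ occur in order of decreasing $v$. It is therefore equal to
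\[
(W_{P,1}\cdots W_{P,P})\cdots(W_{2,1}\cdots W_{2,P})(W_{1,1}\cdots W_{1,P}).
\]
By \eqref{W}, this is the action of $W$ on the tensor product of the $A$-module $V^{\ot P}$, with its factors numbered backwards, and the $A^*$-module $(A^*)^{\ot P}$. Its $N$th power is $I$, which proves the claim.
\end{proof}

Let $R$ be the Grothendieck ring of $A$-modules. We use the same letter for a module and for its class in $R$. Duality is an anti-involution $x\mapsto x^*$ of $R$. Let $\tau:R\to\Z$ be given by $\tau(V)=\dim V^A$, so that $\tau=\nu_1$. The classes of simple modules are orthonormal for the form $\tau(xy^*)$. Hence $\tau(xy)=\tau(yx)$, the form $\tau(xy)$ is nondegenerate modulo every prime, and $R\ot\Q$ is semisimple. The class of the regular module satisfies $xA=Ax=\dim(x)A$ and $\tau(A)=1$.

\begin{proposition}\label{ladic}
There is a finite set $\mathcal N$ of additive functions on $R$, each taking the value $1$ at $A$, such that $\nu_\ell\in\mathcal N$ for all but finitely many primes $\ell$.
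\end{proposition}

\begin{proof}
Let $\chi_1,\dots,\chi_h$ be the irreducible characters of $R\ot\overline{\Q}$. Since $\tau$ is a trace, $\tau=\sum_i\kappa_i\chi_i$ with $\kappa_i\in\overline{\Q}$. Let $\ell\ne p$ be a prime which does not divide the discriminant of the regular trace form of $R$. Then $R/\ell R$ is semisimple.

The function $\nu_\ell$ is additive. Indeed, $(V\oplus V')^{\ot\ell}$ is a direct sum of words in $V$ and $V'$. The rotation permutes the nonconstant words freely, so they contribute $0$ to the Brauer trace. Fix an embedding $\overline{\Q}\subset\overline{\Q}_\ell$, and extend $\nu_\ell$, $\tau$ and the $\chi_i$ to $\Z_\ell$-linear maps $R\ot\Z_\ell\to\overline{\Q}_\ell$.

Let $V$ be a module, and let $T_r$ be the rotation of $(V^{\ot\ell^{r+1}})^A$. Then $T_r^{\ell^r}$ is the rotation $\rho_\ell$ attached to the module $V^{\ot\ell^r}$. By Lemma \ref{orbit}, the multiplicities of its eigenvalues other than $1$ tend to $0$ in $\Z_\ell$. Thus
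\begin{equation}\label{dwork}
\nu_\ell(V^{\ell^r})-\tau(V^{\ell^{r+1}})\longrightarrow0\qquad(r\to\infty).
\end{equation}
Suppose that $V^{\ell^m}\equiv V\pmod{\ell R}$ for some $m\ge1$. Then $x=\lim_jV^{\ell^{mj}}$ exists in $R\ot\Z_\ell$, and satisfies $x\equiv V\pmod\ell$ and $x^{\ell^m}=x$. By \eqref{dwork}, $\nu_\ell(x)=\tau(x^\ell)$. In any representation of $R\ot\overline{\Q}_\ell$, the nonzero eigenvalues of $x$ are roots of unity of order prime to $\ell$. Choose $\phi\in\operatorname{Gal}(\overline{\Q}_\ell/\Q_\ell)$ which raises all such roots of unity to the power $\ell$. Then
\begin{equation}\label{galois}
\nu_\ell(x)=\sum_i\kappa_i\chi_i(x^\ell)=\sum_i\kappa_i\,\phi(\chi_i(x)).
\end{equation}

Every element of $R/\ell R$ is the class of a module. Moreover $R/\ell R$ is a product of matrix algebras over finite fields, so it is spanned by central multiples of idempotents. Each of these satisfies $y^{\ell^m}=y$ for some $m\geq1$. By Nakayama's lemma, the elements $x$ constructed above span $R\ot\Z_\ell$. The two outer terms of \eqref{galois} are $\Z_\ell$-linear in $x$, so $\nu_\ell=\sum_i\kappa_i\,\phi\circ\chi_i$ on $R$.

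Composition with $\phi$ permutes the characters $\chi_i$ of $R$. So there are at most $h!$ possibilities for $\nu_\ell$. Finally, $A^2=dA$ shows that $\chi_i(A)\in\Z$, whence $\nu_\ell(A)=\tau(A)=1$.
\end{proof}

\begin{theorem}\label{period}
Let $A$ be a semisimple Hopf algebra over $\overline{\F}_p$ with a pivotal element. There is an integer $M$ of the form $Np^{c}$ such that, for $n$ prime to $Np$, the function $\nu_n$ depends only on $n$ modulo $M$. For such $n$ it is additive, and $\nu_n(A)=1$.
\end{theorem}

\begin{proof}
We may assume that every element of $\mathcal N$ is of the form $\nu_\ell$, and so has values in $\cO$. Let $n$ be prime to $Np$. By Dirichlet's theorem and Proposition \ref{ladic}, for each $j$ there is a prime $\ell_j\equiv n\pmod{Np^{2j}}$ with $\nu_{\ell_j}\in\mathcal N$. By Proposition \ref{padic}, $\nu_{\ell_j}(V)\to\nu_n(V)$ in $\cO$ for every module $V$. Since $\mathcal N$ is finite, it follows that $\nu_n\in\mathcal N$.

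Choose $s$ so large that distinct elements of $\mathcal N$ are incongruent modulo $p^{s+1}$. By Proposition \ref{padic} again, we may take $M=Np^{2s}$.
\end{proof}

As a first consequence we obtain Cauchy's theorem for the primes other than $p$.

\begin{theorem}\label{cauchy}
Let $A$ be as in Theorem \ref{period}, and let $\ell\ne p$ be a prime. The following are equivalent:

\noindent(i) $\ell$ does not divide $d$.

\noindent(ii) $\ell$ does not divide $N$.

\noindent(iii) The algebra $R/\ell R$ is semisimple.
\end{theorem}

\begin{proof}
(i) implies (ii): Let $n=\ell^r$. On $A^{\ot n}\ot A^*$ let $W_v$ denote $W$ acting on the $v$th factor $A$ and on $A^*$. Let $c$ be the cyclic permutation of the factors $A$ with $cW_vc^{-1}=W_{v+1}$, and put $T_r=W_1c$. By \eqref{W}, $T_r^n=W_1\cdots W_n$ is the action of $W$ on $A^{\ot n}\ot A^*$. Now $A^{\ot n}$ is free of rank $d^{n-1}$. So an eigenvalue of $W$ on $A\ot A^*$ of multiplicity $m>0$ is an eigenvalue of $T_r^n$ of multiplicity $md^{n-1}$. As $\ell\nmid d$, these numbers do not tend to $0$ in $\Z_\ell$. By Lemma \ref{orbit}, every eigenvalue of $W$ has order prime to $\ell$. The unipotent part of $W$ has $p$-power order, so $\ell\nmid N$.

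(ii) implies (iii): Choose $r\ge1$ such that $n=\ell^r\equiv1\pmod M$. Then $\nu_n=\nu_1=\tau$ by Theorem \ref{period}. For a module $V$, the number $\nu_n(V)$ is a sum of $\tau(V^n)$ roots of unity of $\ell$-power order. Hence $\tau(V^n)\equiv\tau(V)\pmod\ell$. Thus $\tau(x^n)=\tau(x)$ on $R/\ell R$, and so $\tau$ vanishes on nilpotent elements. The radical of $R/\ell R$ therefore lies in the kernel of the nondegenerate form $\tau(xy)$, and is zero.

(iii) implies (i): The class of $A$ in $R/\ell R$ is central and nonzero, and $A^2=dA$.
\end{proof}

The equivalence of (i) and (ii) was known in characteristic $0$, by \cite{EG2} and \cite{KSZ2}.

\section{Kaplansky's conjecture in odd dimension}

We begin with a result in which the dimension plays no role.

\begin{theorem}\label{real}
Let $A$ be a semisimple Hopf algebra over $\overline{\F}_p$, and let $a$ be a pivotal element with $a^2=g$. Then $\Br(a|V)=\Br(a^{-1}|V)$ for every $A$-module $V$.
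\end{theorem}

\begin{proof}
Here $\gamma(x)=axa$, which is a coalgebra automorphism of order prime to $p$. So $\sigma(f)=f\circ\gamma$ is an algebra automorphism of $A^*$ of the same order. Put $\lambda(f)=f(\Lambda)$. Then $\lambda(1)=\e(\Lambda)=1$, and the second formula in \eqref{radford} says that $\lambda(ff')=\lambda(f'\sigma(f))$. Let $Y$ and $t$ be given by Lemma \ref{twisted} for $B=A^*$. Since $\tr(t)\ne0$, we have $\Br(t)\ne0$.

In $A\ot A^*$ we have $(I\ot\sigma)(W)=(\gamma\ot I)(W)$. On $V\ot Y$ this reads $(1\ot t)W(1\ot t)^{-1}=(a\ot1)W(a\ot1)$, that is,
\[
(a^{-1}\ot t)\,W=W\,(a\ot t).
\]
So $a^{-1}\ot t$ and $a\ot t$ are conjugate. Take Brauer traces and cancel $\Br(t)$.
\end{proof}

In odd dimension such an element $a$ always exists.

\begin{lemma}\label{pivot}
Let $A$ be a semisimple Hopf algebra of odd dimension over $\overline{\F}_p$, where $p>2$. Then $A$ has a pivotal element $a$ with $a^2=g$.
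\end{lemma}

\begin{proof}
The order $m$ of $g$ is odd, and $\eta=S^{2m}$ satisfies $\eta^2=I$ by \eqref{radford}. Let $d_\pm$ be the dimensions of the $\pm1$ eigenspaces of $\eta$, and let $e=d_+-d_-$. This is an odd integer.

For $n=2^r$ consider the rotation $\rho_n$ of $(A^{\ot n})^A$ attached to the regular module and to $\psi=S^{-2}$. The operator $T_r=\rho_n^m$ satisfies $T_r^n=\eta^{\ot n}$. The map $y\mapsto\Lambda\cdot(1\ot y)$ is a linear isomorphism $A^{\ot(n-1)}\to(A^{\ot n})^A$. It intertwines $\eta^{\ot(n-1)}$ and $\eta^{\ot n}$, because $\eta$ is a Hopf algebra automorphism and fixes $\Lambda$. So $-1$ is an eigenvalue of $T_r^n$ of multiplicity $(d^{n-1}-e^{n-1})/2$. In $\Z_2$ these numbers tend to $(d^{-1}-e^{-1})/2$. By Lemma \ref{orbit} we get $e=d$, so $\eta=I$. Hence $S^2=(S^4)^{(m+1)/2}$, and we may take $a=g^{(m+1)/2}$.
\end{proof}

\begin{theorem}\label{burnside}
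Let $A$ be a semisimple Hopf algebra of odd dimension over an algebraically closed field $k$ of characteristic $p>2$. Then the trivial module is the only self-dual simple $A$-module.
\end{theorem}

\begin{proof}
We first reduce to $k=\overline{\F}_p$. Take a basis of $A$ consisting of matrix units. The structure constants of $A$ in this basis, and the coordinates of $g$, lie in a finitely generated $\F_p$-subalgebra $D\subset k$. By the Nullstellensatz there is a homomorphism $D\to\overline{\F}_p$. It specializes $A$ to a Hopf algebra over $\overline{\F}_p$ with the same matrix blocks, on whose primitive central idempotents the antipode induces the same permutation. Self-dual simple modules correspond to the fixed points of this permutation, so the reduction is complete.

Choose a pivotal element $a$ by Lemma \ref{pivot}. By Theorem \ref{cauchy}, $N$ is odd and $R/2R$ is semisimple. Let $\mathcal S$ be the set of self-dual simple modules. We claim that $\nu_2(V)=1$ for all $V\in\mathcal S$.

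Let $w\in R/2R$ be the class of $\bigoplus_{V\in\mathcal S}V$. For $x=\sum_Vx_VV\in R/2R$ we have
\[
\tau(x^2)=\sum_Vx_Vx_{V^*}=\sum_{V\in\mathcal S}x_V=\tau(wx).
\]
Therefore $\tau(wxx')=\tau((xx')^2)=\tau((x'x)^2)=\tau(wx'x)=\tau(xwx')$ for all $x,x'$. This means that $w$ is central. The center of $R/2R$ is a product of finite fields of characteristic $2$, so $w$ has a unique central square root $y$. As $w^*=w$, uniqueness gives $y^*=y$, and thus $w=yy^*$. Let $Y$ be a module with class $y$, and put $X=Y\ot Y^*$. Then every $V\in\mathcal S$ occurs in $X$ with odd multiplicity.

Let $y_i$ and $y^i$ be dual bases of $Y$ and $Y^*$. The tensor $\sum_iy_i\ot y^i$ is invariant, and by Lemma \ref{rot} so is $\sum_jy^j\ot a^{-1}y_j$. Hence
\[
b=\sum_{i,j}(y_i\ot y^j)\ot(a^{-1}y_j\ot y^i)\in X\ot X
\]
is invariant, and it is clearly nondegenerate. Since $a^{-1}\ot a^{-1}$ fixes $\sum_jy_j\ot y^j$, we have
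\[
\rho_2(b)=\sum_{i,j}(a^{-1}y_j\ot y^i)\ot(a^{-1}y_i\ot a^{-1}y^j)=b.
\]
Write $X=\bigoplus_VV\ot M_V$, summed over the simple modules, and let $V\in\mathcal S$. The space $(V\ot V)^A$ is spanned by one tensor $\beta$, and $\rho_2(\beta)=\nu_2(V)\beta$ with $\nu_2(V)=\pm1$. An invariant tensor pairs the isotypic component of $V$ only with that of $V^*\cong V$. So the corresponding component of $b$ is $\beta\ot b_V$, with $b_V\in M_V\ot M_V$ nondegenerate. If $\nu_2(V)=-1$, then $\rho_2(b)=b$ forces $b_V$ to be skew-symmetric. This is impossible, since $\dim M_V$ is odd and $p\ne2$. The claim is proved.

For a simple module $V\notin\mathcal S$ we have $\nu_2(V)=0$. Since $2$ is prime to $Np$, Theorem \ref{period} gives
\[
1=\nu_2(A)=\sum_V\dim(V)\,\nu_2(V)=\sum_{V\in\mathcal S}\dim V.
\]
So $\mathcal S$ consists of the trivial module alone.
\end{proof}

This result was known in characteristic $0$, and for cosemisimple $A$ in characteristic $p$ \cite{KSZ1}. We can now prove our main theorem.

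\begin{theorem}\label{main}
Let $A$ be a Hopf algebra of odd dimension over any field $k$ of characteristic different from $2$. If $A$ is semisimple {\bf or} cosemisimple, then $S^2=I$, and both $A$ and $A^*$ are unimodular.
\end{theorem}

\begin{proof}
For characteristic $0$ see \cite{LR1,LR2}, so let the characteristic be $p>2$. Passing to $A^*$ if necessary, we may assume that $A$ is semisimple, and hence unimodular. The condition $\e(\Lambda)\ne0$ is preserved by field extensions, so we may also assume that $k$ is algebraically closed. We have to show that $S^2=I$ and $g=1$. If either fails, adjoin to the ring $D$ in the proof of Theorem \ref{burnside} the inverse of a nonzero entry of $S^2-I$ or of a nonzero coordinate of $g-1$. Specializing then gives a counterexample over $\overline{\F}_p$. So let $k=\overline{\F}_p$.

Let $a$ be as in Lemma \ref{pivot}, and put $\chi(V)=\Br(a|V)$. By Theorem \ref{real},
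\[
\chi(V^*)=\Br(a^{-1}|V)=\chi(V).
\]
By Theorem \ref{burnside}, the nontrivial simple modules fall into pairs $\{V,V^*\}$ with $V\not\cong V^*$. Choosing one module from each pair, we obtain
\[
\chi(A)=1+2\sum\dim(V)\,\chi(V).
\]
The sum is an algebraic integer, so $\chi(A)\ne0$. But if $a\ne1$, then $A$ is free over the group algebra of the nontrivial group generated by $a$, and $\chi(A)=0$. Hence $a=1$, which gives $S^2=I$ and $g=a^2=1$.
\end{proof}

\section{Applications}

In this section $k$ is any algebraically closed field of characteristic $p>2$.

\begin{corollary}\label{coss}
Let $A$ be a semisimple Hopf algebra of odd dimension $d$ over $k$. Then $A$ is cosemisimple if and only if $p\nmid d$. In this case $A$ lifts to a semisimple Hopf algebra in characteristic zero. For each odd $d$ prime to $p$ there are only finitely many isomorphism classes of such $A$.
\end{corollary}

\begin{proof}
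A Hopf algebra is semisimple and cosemisimple if and only if $\tr(S^2)\ne0$ \cite{LR2,R2}. By Theorem \ref{main}, $\tr(S^2)=d$ in $k$. The remaining statements follow from \cite[Theorem 2.1]{EG1} and from \c Stefan's finiteness theorem for semisimple and cosemisimple Hopf algebras \cite{St}.
\end{proof}

That a semisimple Hopf algebra of dimension $d>2$ is cosemisimple was known for $p>d^{\varphi(d)/2}$ \cite[Theorem 4.2]{EG1}. The corollary shows that, for odd $d$ and odd $p$, the hypothesis of cosemisimplicity in all the results of \cite{EG1} may be replaced by the condition $p\nmid d$.

\begin{corollary}
Let $A$ be a semisimple Hopf algebra of odd dimension over $k$. Then the dimension of every simple $A$-module $V$ is prime to $2p$.
\end{corollary}

\begin{proof}
We argue as in \cite{KSZ1} and \cite{La}. The module $V\ot V^*$ is self-dual and contains the trivial module exactly once. By Theorem \ref{burnside} its other simple constituents come in dual pairs, so $(\dim V)^2$ is odd. Since $S^2=I$, the trace is a homomorphism of modules from $V\ot V^*=\End(V)$ onto $k$. By semisimplicity it is nonzero on the invariants, which are the scalars. So $\dim V\ne0$ in $k$.
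\end{proof}

When $p$ divides $d$, the algebra $A^*$ is not semisimple. The next theorem says that its projective modules behave like those of a finite group. The proof uses the map dual to the $p$th power map, as in K\"ulshammer's work \cite{Ku}.

\begin{theorem}\label{dickson}
Let $A$ be a semisimple Hopf algebra of odd dimension $d$ over $k$. Then the largest power of $p$ dividing $d$ divides the dimension of every projective $A^*$-module.
\end{theorem}

\begin{proof}
Let $C\subset A$ be the subalgebra of cocommutative elements, viewed as the linear forms on $A^*$ which vanish on commutators. By Theorem \ref{main} and \eqref{radford}, $\Lambda\in C$. Define $\Phi:C\to C$ by $(\Phi z)(f)=z(f^p)^{1/p}$. This map is additive and fixes the character of every $A^*$-module. It is also multiplicative. Indeed, $z\ot z'$ vanishes on the commutators of $A^*\ot A^*$, so
\[
(zz')(f^p)=(z\ot z')(\Delta(f)^p)=\sum z\big((f^{(1)})^p\big)\,z'\big((f^{(2)})^p\big),
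\]
where $\Delta(f)=\sum f^{(1)}\ot f^{(2)}$.

Let $G$ be the Grothendieck ring of $A^*$-modules. Taking characters embeds $G\ot k$ in $C$, as the space of forms which vanish on $\operatorname{Rad}A^*$. For large $r$ the element $e=\Phi^r\Lambda$ vanishes on the radical, so $e\in G\ot k$. We have $\dim(e)=\e(e)=1$. Applying $\Phi^r$ to the identity $x\Lambda=\dim(x)\Lambda$ for a character $x$ gives $xe=\dim(x)e$. Thus $e$ is an idempotent which generates a one-dimensional left ideal.

Let $\cO$ be the ring of Witt vectors of $k$, and lift $e$ to an idempotent $\tilde e\in G\ot\cO$. The left ideal generated by $\tilde e$ is a direct summand of rank one, so it equals $\cO\tilde e$. Also $\dim(\tilde e)=1$, since it is a nonzero idempotent of $\cO$. It follows that $x\tilde e=\dim(x)\tilde e$ for all $x\in G\ot\cO$. On the other hand, the class $[A^*]$ of the regular module satisfies $[A^*]x=\dim(x)[A^*]$. Therefore
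\[
[A^*]=[A^*]\tilde e=d\,\tilde e.
\]
So the multiplicity of each simple module $Y$ in $A^*$ is divisible by $d$ in $\cO$. If $P$ is the projective cover of $Y$, this multiplicity is $\dim\Hom_{A^*}(P,A^*)$. That number equals $\dim P$, because $A^*$ is a Frobenius algebra.
\end{proof}

For $A^*$ a group algebra this is Dickson's theorem. For a nonsemisimple Hopf algebra with $S^2=I$, it was known that $p$ divides the dimension of every projective module \cite{Lo}.

\section{When the dual of a semisimple Hopf algebra is unimodular}

In even dimension there are always nontrivial self-dual simple modules, and the proof of Theorem \ref{main} breaks down. Lemma \ref{twisted} still gives some information. The congruence condition below, and the way it is used, resemble the self-conjugacy condition in the theory of difference sets \cite{T}.

Let $A$ be a semisimple Hopf algebra of any dimension over a field of characteristic $p$, and let $m$ be the order of the map $\gamma$ in \eqref{radford}. Since $\gamma^2(x)=gxg$, the number $m$ divides twice the order of $g$.

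\begin{theorem}\label{selfconj}
If $p^r\equiv-1\pmod m$ for some $r\ge1$, then $A^*$ is unimodular and $S^4=I$. In particular this holds if some power of $p$ is congruent to $-1$ modulo twice the exponent of the group of grouplike elements of $A$.
\end{theorem}

\begin{proof}
We may assume that the field is algebraically closed. The hypothesis implies that $m$ is prime to $p$. As in the proof of Theorem \ref{real}, Lemma \ref{twisted} applies to the automorphism $\sigma(f)=f\circ\gamma$ of $A^*$ and the form $\lambda(f)=f(\Lambda)$. It gives $Y$ and $t$ with $t^m=I$ and $\tr(t)\ne0$. Then
\[
\tr(t^{-1})=\tr(t^{p^r})=\tr(t)^{p^r}\ne0.
\]
Define $z\in A$ by $f(z)=\tr(ft^{-1}|Y)$ for $f\in A^*$. Then $\e(z)\ne0$ and $(ff')(z)=(f'\sigma^{-1}(f))(z)$. The second identity means that $\Delta^{op}(z)=(I\ot\gamma^{-1})\Delta(z)$.

By \eqref{radford} we have $\gamma^{-1}(y)=g^{-1}S^2(y)$, so $\gamma(x)\gamma^{-1}(y)=S^2(xy)$ for all $x,y\in A$. Hence $\Delta^{op}(\Lambda z)=(I\ot S^2)\Delta(\Lambda z)$. But $\Lambda z=\e(z)\Lambda$ is a nonzero multiple of $\Lambda$. Comparing with \eqref{radford}, we get $(I\ot\gamma)\Delta(\Lambda)=(I\ot S^2)\Delta(\Lambda)$. The tensor $\Delta(\Lambda)$ is nondegenerate, so $\gamma=S^2$. Thus $g=1$ and $S^4=I$.
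\end{proof}

\begin{remark}
Theorem \ref{selfconj} gives $S^4=I$ and not $S^2=I$. To settle the conjecture in even dimension along these lines, one would have to remove the congruence condition and also exclude the case where $S^2$ has order $2$. In characteristic $2$ the obstacle is different: Theorem \ref{cauchy} says nothing about the prime $\ell=p$.
\end{remark}

\end{document}
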